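\documentclass[11pt]{amsart}
\usepackage{amsmath, amsthm, amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand\bba{\mathbb{A}}
\newcommand\PP{\mathbb{P}}
\newcommand\FF{\mathbb{F}}
\newcommand\OO{\mathcal{O}}
\newcommand\qb{\overline{\mathbb{Q}}}
\newcommand\la{\underline{\alpha}}
\newcommand\ua{\overline{\alpha}}

\begin{document}

\title[Kawaguchi--Silverman implies dynamical Mordell--Lang]{The Kawaguchi--Silverman conjecture implies the dynamical Mordell--Lang conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Kawaguchi--Silverman conjecture on arithmetic degrees implies the dynamical Mordell--Lang conjecture for all dominant rational self-maps over the algebraic numbers. The second conjecture has often been assumed in work on the first, and our result shows that it is a necessary condition. From a Zariski dense orbit that returns infinitely often to a proper closed subset, we construct, in one more dimension, a Zariski dense orbit whose lower arithmetic degree is smaller than the first dynamical degree. For a variant of the construction, we compute the lower and upper arithmetic degrees exactly in terms of the return times. In positive characteristic, the same idea gives a polynomial endomorphism of affine three-space and a point whose arithmetic degree does not exist.
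\end{abstract}

\maketitle

\section{Introduction}\label{intr}

Unless we say otherwise, varieties are irreducible and defined over $\qb$. Let $f: X \dashrightarrow X$ be a dominant rational self-map of a projective variety. We write $\delta_i(f)$ for its dynamical degrees, $I(f)$ for its indeterminacy locus, and $X(\qb)_f$ for the set of points $P$ whose forward orbit $\OO_f(P)$ never meets $I(f)$. Fix an ample height $h_H$ and put $h_H^+ = \max\{h_H, 1\}$. The \textit{lower} and \textit{upper arithmetic degrees} of $P \in X(\qb)_f$ are
\[ \la_f(P) = \liminf_{n \to \infty} h_H^+(f^n(P))^{1/n}, \qquad \ua_f(P) = \limsup_{n \to \infty} h_H^+(f^n(P))^{1/n}. \]
If they agree, we say that the \textit{arithmetic degree} $\alpha_f(P)$ exists. This paper concerns two central conjectures of arithmetic dynamics.

\begin{conjecture}[Kawaguchi--Silverman \cite{Si14, KS16}]\label{ksc}
Let $f$ be a dominant rational self-map of a normal projective variety $X$, and let $P \in X(\qb)_f$. If $\OO_f(P)$ is Zariski dense, then $\alpha_f(P)$ exists and equals $\delta_1(f)$.
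\end{conjecture}

\begin{conjecture}[Dynamical Mordell--Lang, see \cite{BGT16}]\label{dml}
Let $f$ be a dominant rational self-map of a quasi-projective variety $X$, let $P \in X(\qb)_f$, and let $Y \subset X$ be closed. Then $\{ n \geq 0 : f^n(P) \in Y \}$ is a finite union of arithmetic progressions, where a single integer counts as a progression.
\end{conjecture}

Conjecture \ref{ksc} is often stated only for smooth $X$. We allow singularities, as in \cite{Ma25}, because orbit closures may be singular. Corollary \ref{cor} records what follows from the smooth case alone.

An infinite orbit is called \textit{generic} if it meets every proper closed subset in finitely many points. Conjecture \ref{dml} amounts to the assertion that infinite Zariski dense orbits are generic (Lemma \ref{red}), and in this form it has been used as an input to Conjecture \ref{ksc}. Wang \cite[Theorem 1.3]{Wa22} showed that it implies Conjecture \ref{ksc} for surface maps with $\delta_1 > \delta_2$. Matsuzawa and Wang \cite{MW24} treated generic orbits of maps with $\delta_1 > \delta_2$ in every dimension. Matsuzawa \cite{Ma25} proved that arithmetic degrees exist along generic orbits, so that Conjecture \ref{dml} implies their existence at every point. For surface maps with $\delta_1 > \delta_2$, Xie \cite{Xi24} removed the hypothesis.

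It is natural to hope that Conjecture \ref{ksc} can be proved in general while bypassing Conjecture \ref{dml}. Our main theorem says that this is impossible, even if the condition $\delta_1 > \delta_2$ is relaxed only slightly.

\begin{theorem}\label{main}
Let $N \geq 1$ and $\varepsilon > 0$. Assume that Conjecture \ref{ksc} holds for all maps $F$ in dimension at most $N+1$ with $\delta_2(F) \leq \delta_1(F)^{1+\varepsilon}$. Then Conjecture \ref{dml} holds in dimension at most $N$.

Consequently, Conjecture \ref{ksc} is true in all dimensions if and only if Conjecture \ref{dml} is true and Conjecture \ref{ksc} is true for generic orbits.
\end{theorem}

We do not prove or disprove either conjecture over $\qb$. Theorem \ref{main} follows from an unconditional construction, which turns any counterexample to the second into a counterexample to the first. Given rational functions $\varphi \neq 0$ and $c$ on $X$ and an integer $d \geq 2$, we define self-maps $F_k$ of $X \times \PP^k$, for $k = 1, 2$, by
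\begin{equation}\label{maps}
\begin{aligned}
F_1(x, z) &= \big( f(x),\ \varphi(x) z^d + c(x) \big), \\
F_2(x, y, z) &= \big( f(x),\ \varphi(x) z,\ \varphi(x)(z^d + y) + c(x) \big).
\end{aligned}
\end{equation}
Both are dominant, and $F_2$ is birational whenever $f$ is.

\begin{theorem}\label{con}
Let $f$ be a dominant rational self-map of a projective variety $X$ of positive dimension. Suppose that $P \in X(\qb)_f$ has an orbit which is Zariski dense but not generic. Then there are $\varphi$ and $c$ with the following property. For every sufficiently large $d$ and for $k = 1, 2$, each point $Q \in \{P\} \times \bba^k(\qb)$ has a well-defined, Zariski dense $F_k$-orbit, and
\[ \la_{F_k}(Q) \leq \delta_1(f) < d = \delta_1(F_k), \qquad \delta_2(F_k) = d\, \delta_1(f). \]
If $f$ is a polynomial endomorphism of $\bba^N$ and $P \in \bba^N(\qb)$, then $\varphi$ and $c$ can be taken to be polynomials.
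\end{theorem}

Here is the idea. We choose $\varphi$ to vanish on the closed subset that the orbit visits infinitely often. At each visit the fiber map is constant, so all the height accumulated in the fiber is lost. This keeps the lower arithmetic degree small. Between visits, the height in the fiber grows much faster than the height on $X$, and this forces the orbit to be dense.

The construction preserves several natural classes of maps. Recall that a sequence $(u_n)$ is \textit{P-recursive} if it satisfies a nontrivial linear recurrence whose coefficients are polynomials in $n$.

\begin{corollary}\label{cor}
$(1)$ If Conjecture \ref{ksc} holds for smooth varieties of dimension $N+1$, then every Zariski dense orbit on a smooth projective variety of dimension $N \geq 1$ is generic. For $N = 2$, Conjecture \ref{dml} follows for all surfaces.

\smallskip $(2)$ If Conjecture \ref{ksc} holds for polynomial endomorphisms of $\bba^{N+1}$, then every Zariski dense orbit of a polynomial endomorphism of $\bba^N$, $N \geq 1$, is generic.

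\smallskip $(3)$ If Conjecture \ref{ksc} holds for birational self-maps of smooth projective varieties, then every infinite Zariski dense orbit of such a map is generic. Moreover, the zero set of every P-recursive sequence of algebraic numbers is then a finite union of arithmetic progressions.
\end{corollary}

The last conclusion is the algebraic case of a question of Rubel \cite{Ru83}, which is open in general; see \cite{BBY12, Wi15}. By $(2)$, a proof of Conjecture \ref{ksc} for polynomial maps of $\bba^3$ would contain the dynamical Mordell--Lang theorem for $\bba^2$ over $\qb$, due to Xie \cite{Xi17}.

With one more variable, the arithmetic degrees can be computed exactly.

\begin{theorem}\label{exact}
Let $f$ be a dominant rational self-map of a projective variety $X$ of positive dimension, and let $P \in X(\qb)_f$ have Zariski dense orbit. Let $\varphi \neq 0$ be a rational function which is regular at every point of $\OO_f(P)$, and put $R = \{ n \geq 0 : \varphi(f^n(P)) = 0 \}$. Fix integers $b > \delta_1(f)$ and $d \geq 5b$, and consider the self-map
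\[ F(x, t, z) = \big( f(x),\ t^b,\ \varphi(x) z^d + t^b \big) \]
of $X \times \PP^1 \times \PP^1$. Then $\delta_1(F) = d$. For every sufficiently large integer $a$, the point $Q = (P, a, a)$ has a well-defined, Zariski dense $F$-orbit, and the following hold.

\smallskip $(1)$ If $R$ is finite, then $\alpha_F(Q) = d$.

\smallskip $(2)$ If $R = \{ n_1 < n_2 < \cdots \}$ is infinite, then
\[ \la_F(Q) = b \quad \text{and} \quad \ua_F(Q) = b^{\rho} d^{1-\rho}, \qquad \text{where } \rho = \liminf_{i \to \infty} \frac{n_i}{n_{i+1}}. \]
\end{theorem}

Thus the finiteness of $R$ is \textit{equivalent} to Conjecture \ref{ksc} for one explicit point.

In positive characteristic the analogue of Conjecture \ref{dml} is false, by an example of Lech \cite{Le53}. There our construction has an unconditional consequence.

\begin{theorem}\label{charp}
Let $p$ be a prime and $d \geq 2$. Over $\FF_p(T)$, consider
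\[ F: \bba^3 \to \bba^3, \quad (u, v, z) \mapsto \big( Tu,\ (1-T)v,\ (u+v-1)z^d + T \big), \]
and $Q = (1, 1, T)$. Then $\OO_F(Q)$ is Zariski dense, and
\[ \la_F(Q) = 1 \ < \ \ua_F(Q) = d^{\,1-1/p} \ < \ \delta_1(F) = d. \]
In particular, the arithmetic degree of $Q$ does not exist.
\end{theorem}

This contradicts the existence of arithmetic degrees in positive characteristic, conjectured in the introduction of \cite{Zh26}, and with it the equality conjectured there.

\begin{remark}
Several ingredients of the proofs are familiar. Comparing two rates of height growth is the method by which Xie and Yang \cite{XY} prove cases of Conjecture \ref{dml}. Lemma \ref{runs} is a weak form of the density zero theorem for return sets in \cite{BGT15}. Lemma \ref{curve} adapts the fact, due to Bedford and Smillie \cite{BS91}, that a H\'enon map has no invariant curve. The new point is to collapse the fiber at the return times, and to show that the resulting orbit is still dense.
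\end{remark}

Sections \ref{prel} and \ref{tel} contain preliminaries and two technical lemmas. Theorems \ref{con} and \ref{main} are proved in Section \ref{pf1}, and the other results in Section \ref{pf2}.

\section{Preliminaries}\label{prel}

Dynamical degrees are birational invariants, so on a singular variety they may be computed on a resolution. They satisfy $\delta_2(f) \leq \delta_1(f)^2$; see \cite{Da20}. We use two further results. The first is the inequality
\begin{equation}\label{fund}
\ua_f(P) \leq \delta_1(f) \qquad (P \in X(\qb)_f),
\end{equation}
proved in \cite[Theorem 1.4]{Ma20} for smooth $X$ and in \cite[Proposition 3.11]{JSXZ21} in general. The second is the product formula of Dinh and Nguy\^en \cite{DN11}. If $F$ is a dominant rational self-map of $X \times \PP^k$ lying over $f$, with relative dynamical degrees $\delta_j(F | X)$, then
\begin{equation}\label{prod}
\delta_i(F) = \max_j \delta_j(F | X)\, \delta_{i-j}(f).
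\end{equation}

For the maps \eqref{maps}, the restriction of $F_k^n$ to a general fiber is a polynomial map of degree $d^n$. It is a composition of H\'enon automorphisms when $k = 2$. So the relative dynamical degrees are $(1, d)$ for $F_1$ and $(1, d, 1)$ for $F_2$. If $\dim X \geq 1$ and $d > \delta_1(f)$, then \eqref{prod} gives
\begin{equation}\label{degs}
\delta_1(F_k) = d, \qquad \delta_2(F_k) = d\, \delta_1(f).
\end{equation}

For $\xi = (\xi_1, \dots, \xi_M) \in \qb^M$, let $h(\xi)$ be the absolute logarithmic height of $[1 : \xi_1 : \cdots : \xi_M]$, and let $h^+ = \max\{h, 1\}$. Then $\max_i h(\xi_i) \leq h(\xi) \leq \sum_i h(\xi_i)$. For $\xi, \xi' \in \qb$ we have $h(\xi^d) = d\, h(\xi)$,
\[ h(\xi \xi') \leq h(\xi) + h(\xi'), \qquad h(\xi \pm \xi') \leq h(\xi) + h(\xi') + \log 2, \]
and $h(1/\xi) = h(\xi)$ if $\xi \neq 0$. If $\sum_{i=0}^r a_i \xi^i = 0$ with $a_r \neq 0$, then Cauchy's bound at each place gives
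\begin{equation}\label{root}
h(\xi) \leq \sum_{i=0}^r h(a_i) + \log 2.
\end{equation}
See \cite[Chapter 1]{BG06} for these facts and for Northcott's theorem.

For the rest of this section, $f$ is a dominant rational self-map of a projective variety $X \subset \PP^M$, $P \in X(\qb)_f$, and $P_n = f^n(P)$.

\begin{lemma}\label{chart}
After a linear change of coordinates, the whole orbit lies in $X^{\circ} = X \cap \bba^M$. Put $\eta_n = h^+(P_n)$. For every rational function $\psi$ which is regular at all the $P_n$, there is a constant $B$ such that
\[ h(\psi(P_n)) \leq B \eta_n \quad \text{and} \quad \eta_{n+1} \leq B \eta_n \qquad (n \geq 0). \]
\end{lemma}

\begin{proof}
Let $K$ be a number field over which $X$, $f$ and $P$ are defined. Every $P_n$ is $K$-rational. A linear form whose coefficients are linearly independent over $K$ vanishes at no $K$-rational point, and we take it to define the hyperplane at infinity.

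The locus in $X^{\circ}$ where $\psi$ is regular is covered by finitely many open sets, on each of which $\psi$ is a quotient of polynomials with nonvanishing denominator. This gives the first inequality. For the second, apply the first to the compositions of $f$ with the $M$ coordinate functions.
\end{proof}

\begin{lemma}\label{runs}
Assume that $\dim X \geq 1$ and that $\OO_f(P)$ is Zariski dense. Let $\psi \neq 0$ be a rational function which is regular at all the $P_n$.

\smallskip $(1)$ For every $L \geq 0$, there are infinitely many $n$ such that none of $\psi(P_n), \dots, \psi(P_{n+L})$ is zero.

\smallskip $(2)$ There is $L \geq 0$ such that for no $n$ are all of $\psi(P_n), \dots, \psi(P_{n+L})$ zero.
\end{lemma}

\begin{proof}
Every tail of the orbit is dense. For $(1)$, apply this to the nonzero function $\prod_{j=0}^L \psi \circ f^j$.

For $(2)$, let $S_j$ be the set of points $P_n$ with $\psi(P_n) = \cdots = \psi(P_{n+j}) = 0$, and let $Z_j$ be its closure. The $Z_j$ form a decreasing chain of proper closed subsets, so $Z_{L-1} = Z_L$ for some $L \geq 1$. Since $f(S_L) \subset S_{L-1}$, we have $f(Z_L \setminus I(f)) \subset Z_L$. If $S_L$ were nonempty, $Z_L$ would therefore contain a tail of the orbit. Hence $S_L$ is empty.
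\end{proof}

\begin{lemma}\label{dec}
Assume that $\OO_f(P)$ is infinite. There are $m \geq 0$ and $s \geq 1$ such that the closures
\[ W_j = \overline{ \{ P_{m+j+sn} : n \geq 0 \} } \qquad (j \geq 0) \]
are irreducible of the same positive dimension, $W_{j+s} = W_j$, and $f$ maps $W_j$ dominantly to $W_{j+1}$.
\end{lemma}

\begin{proof}
By noetherianity, choose $m$ and $s$ so that $W_0$ is minimal among closed sets of this form. Then $W_s = W_0$. Hence $f^s$, which is regular at every orbit point, maps $W_0$ onto a dense subset of itself. It therefore permutes the irreducible components of $W_0$, and some power $f^{sr}$ preserves each of them. The points $P_{m+srn}$ all lie in one component, so minimality shows that $W_0$ is irreducible. Finally, $W_{j+1}$ is the closure of the image of $W_j$, and the other assertions follow.
\end{proof}

\begin{lemma}\label{red}
Conjecture \ref{dml} holds in dimension at most $N$ if and only if every infinite Zariski dense orbit on a normal projective variety of dimension at most $N$ is generic.
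\end{lemma}

\begin{proof}
By Lemma \ref{runs}(1), the set of times at which a dense infinite orbit lies in a proper closed subset has arbitrarily long gaps. So it contains no infinite arithmetic progression, and Conjecture \ref{dml} makes it finite.

For the converse, we may replace $X$ and $Y$ by their projective closures, and assume that the orbit is infinite. Take $W_j$ as in Lemma \ref{dec}, and let $\nu: W_j' \to W_j$ be the normalization. By its universal property, the self-map of $W_j'$ induced by $f^s$ is regular above every point where $f^s|_{W_j}$ is regular. Hence the $f^s$-orbit of $P_{m+j}$ lifts to a well-defined dense orbit on $W_j'$, which is generic by assumption. So either $W_j \subset Y$, or only finitely many $P_{m+j+sn}$ lie in $Y$. Letting $j = 0, \dots, s-1$ gives the conclusion.
\end{proof}

\section{Technical lemmas}\label{tel}

Keep the notation of Lemma \ref{chart}. Let $\varphi \neq 0$ be a regular function on $X^{\circ}$, and let $c$ be one of the $M$ coordinate functions on $X^{\circ}$. Put
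\[ R = \{ n \geq 0 : \varphi(P_n) = 0 \}. \]
Choose $B \geq 2$ as in Lemma \ref{chart} for $\psi = \varphi$. Note that $B$ does not depend on $c$, and that $h(c(P_n)) \leq \eta_n$.

Any $Q \in \{P\} \times \bba^k(\qb)$ has a well-defined $F_k$-orbit in $X^{\circ} \times \bba^k$. We write it as $(P_n, y_n, z_n)$, with the convention that $y_n = 0$ for all $n$ when $k = 1$. In both cases,
\begin{align}
y_{n+1} = 0, \quad z_{n+1} &= c(P_n) && \text{if } n \in R, \label{reset} \\
z_n^d &= \frac{z_{n+1} - c(P_n)}{\varphi(P_n)} - y_n && \text{if } n \notin R. \label{step}
\end{align}

The first lemma shows that, between two returns, the height in the fiber outgrows the height on $X$.

\begin{lemma}\label{esc}
Assume that $d \geq 7MB^2$. Let $m < m'$ be consecutive elements of $R$, and suppose that $\eta_m \leq M h(c(P_m))$. Then
\begin{equation}\label{grow}
h(z_n) \geq \frac{2^{\,n-m-1}}{MB}\, \eta_n \qquad (m < n \leq m').
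\end{equation}
\end{lemma}

\begin{proof}
We prove \eqref{grow} together with the inequality $h(y_n) \leq h(z_n)$, by induction on $n$. For $n = m+1$, both follow from \eqref{reset}, because
\[ \eta_{m+1} \leq B \eta_m \leq MB\, h(c(P_m)). \]

Suppose that both hold for some $n$ with $m < n < m'$, and put $C = MB^2$. Each of $h(\varphi(P_n))$, $h(c(P_n))$ and $\log 2$ is at most $B\eta_n$, and $B\eta_n \leq C h(z_n)$ by \eqref{grow}. Taking heights in \eqref{step} gives
\[ d\, h(z_n) \leq h(z_{n+1}) + (4C + 1)\, h(z_n). \]
As $d \geq 7C$, it follows that $h(z_{n+1}) \geq 2C h(z_n)$. Since $y_{n+1}$ is either $0$ or $\varphi(P_n) z_n$, we get
\[ h(y_{n+1}) \leq (C+1)\, h(z_n) \leq h(z_{n+1}). \]
Moreover, $\eta_{n+1} \leq B\eta_n$ and $C \geq B$, so
\[ \frac{h(z_{n+1})}{\eta_{n+1}} \geq 2\, \frac{h(z_n)}{\eta_n}. \]
This proves \eqref{grow} for $n+1$.
\end{proof}

The second lemma is needed only for $F_2$.

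\begin{lemma}\label{curve}
Assume that $d \geq 3$. Let $W \subset X^{\circ} \times \bba^2$ be a nonempty closed subset, all of whose components dominate $X$ and have dimension $\dim X + 1$. Then $F_2$ does not map $W$ generically into itself.
\end{lemma}

\begin{proof}
Suppose that it does. Let $\Omega$ be an algebraic closure of $\qb(X)$. Since $\qb(X)$ is finite over $f^*\qb(X)$, the map $f^*$ extends to an automorphism $\sigma$ of $\Omega$. Let $\Gamma \subset \bba^2_{\Omega}$ be the geometric generic fiber of $W \to X$, which is a reduced curve. Let $\Gamma^{\sigma}$ be the curve obtained by applying $\sigma$ to the coefficients of its equation. The automorphism
\[ \Phi(y, z) = \big( \varphi z,\ \varphi (z^d + y) + c \big) \]
of $\bba^2_{\Omega}$ maps $\Gamma$ into $\Gamma^{\sigma}$. These two curves have the same number of components, so $\Phi(\Gamma) = \Gamma^{\sigma}$.

For a polynomial $g \in \Omega[y, z]$, let $\deg_{\Gamma}(g)$ be the total number of poles of $g$, with multiplicity, on the smooth projective models of the components of $\Gamma$. Then
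\[ \deg_{\Gamma^{\sigma}}(y) = \deg_{\Gamma}(y), \qquad \deg_{\Gamma^{\sigma}}(z) = \deg_{\Gamma}(z), \qquad \deg_{\Gamma}(g \circ \Phi) = \deg_{\Gamma^{\sigma}}(g). \]
Since $y \circ \Phi = \varphi z$, we obtain $\deg_{\Gamma}(z) = \deg_{\Gamma}(y)$. Since $z^d = (z \circ \Phi - c)/\varphi - y$, we obtain
\[ d \deg_{\Gamma}(z) \leq \deg_{\Gamma}(z) + \deg_{\Gamma}(y) = 2 \deg_{\Gamma}(z). \]
Hence $y$ and $z$ are constant on every component of $\Gamma$, which is absurd.
\end{proof}

\section{Proofs of Theorems \ref{con} and \ref{main}}\label{pf1}

\begin{proof}[Proof of Theorem \ref{con}]
Choose $X^{\circ}$ as in Lemma \ref{chart}, and let $A$ be its coordinate ring. In the polynomial case we take $X = \PP^N$ and $X^{\circ} = \bba^N$. Let $Y \subsetneq X$ be a closed subset containing infinitely many $P_n$, and choose $0 \neq \varphi \in A$ vanishing on $Y \cap X^{\circ}$. The set $R$ of Section \ref{tel} is then infinite.

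We first choose $c$. By Lemma \ref{runs}(1), there are pairs $m_i < m_i'$ of consecutive elements of $R$ with $m_i' - m_i \to \infty$. Then $m_i \to \infty$. The $P_n$ are distinct and defined over one number field, so Northcott's theorem gives $\eta_{m_i} = h(P_{m_i})$ for large $i$. This height is at most the sum of the heights of the $M$ coordinates. After passing to a subsequence, there is therefore one coordinate function $c$ such that
\[ \eta_{m_i} \leq M h(c(P_{m_i})) \qquad \text{for all } i. \]

Now let $d \geq 7MB^2$ and $d > \delta_1(f)$. The dynamical degrees are given by \eqref{degs}. Fix $k$ and $Q$, and write $Q_n = F_k^n(Q)$. Up to a bounded function, $h(P_n) + h(y_n, z_n)$ is an ample height of $Q_n$. For $m \in R$, the identity \eqref{reset} gives
\[ h(P_{m+1}) + h(y_{m+1}, z_{m+1}) \leq \eta_{m+1} + \eta_m. \]
Since $R$ is infinite, \eqref{fund} yields
\[ \la_{F_k}(Q) \leq \ua_f(P) \leq \delta_1(f). \]

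It remains to show that the orbit of $Q$ is dense. Apply Lemma \ref{dec} to it, and let $W$ be the intersection of $W_0 \cup \cdots \cup W_{s-1}$ with $X^{\circ} \times \bba^k$. The set $W$ contains $Q_n$ for all large $n$. As the orbit of $P$ is dense, some $W_j$ dominates $X$. Since $F_k$ permutes the $W_j$ cyclically and $f$ is dominant, they all do. Let $r \in \{0, \dots, k\}$ be their common relative dimension over $X$. We must show that $r = k$. Lemma \ref{curve} excludes the case $k = 2$, $r = 1$, so we only have to exclude $r = 0$.

Suppose that $r = 0$. Then $z$ is algebraic over $\qb(X)$ on each $W_j$. Hence there is a polynomial
\[ G = \sum_{j=0}^{\ell} a_j z^j \in A[z], \qquad a_{\ell} \neq 0, \]
vanishing on $W$. By \eqref{root} and Lemma \ref{chart}, there is a constant $C'$ such that, for all large $n$,
\begin{equation}\label{alg}
a_{\ell}(P_n) \neq 0 \quad \Longrightarrow \quad h(z_n) \leq C' \eta_n.
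\end{equation}
Choose $L_0 \geq 1$ with $2^{L_0 - 1} > MBC'$. By Lemma \ref{esc}, we have $h(z_n) > C'\eta_n$ whenever $m_i + L_0 \leq n \leq m_i'$. For large $i$, it follows from \eqref{alg} that $a_{\ell}(P_n) = 0$ for all these $n$. Since $m_i' - m_i \to \infty$, this contradicts Lemma \ref{runs}(2).
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Suppose that Conjecture \ref{dml} fails in some dimension at most $N$. By Lemma \ref{red}, there is an infinite, dense, non-generic orbit of a map $f$ on a normal projective variety $X$ with $\dim X \leq N$. Apply Theorem \ref{con} with $k = 1$, and with $d$ so large that $d^{\varepsilon} \geq \delta_1(f)$. The variety $X \times \PP^1$ is normal of dimension at most $N+1$, and
\[ \delta_2(F_1) = d\,\delta_1(f) \leq \delta_1(F_1)^{1+\varepsilon}. \]
But $F_1$ has a dense orbit with $\la_{F_1}(Q) < \delta_1(F_1)$, contrary to the assumption.

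This also proves the ``only if'' part of the last assertion. The ``if'' part follows from Lemma \ref{red}, the case $\dim X = 0$ being trivial.
\end{proof}

\begin{remark}
If $\delta_1(f) = 1$, then $\delta_1(F_k) = \delta_2(F_k)$. So the borderline case $\delta_1 = \delta_2$ of Conjecture \ref{ksc} already implies that infinite dense orbits are generic for every map of first dynamical degree one on a normal projective variety.
\end{remark}

\section{Proofs of the remaining results}\label{pf2}

\begin{proof}[Proof of Corollary \ref{cor}]
If $X$ is smooth, so is $X \times \PP^k$. If $f$ is polynomial, so is $F_1$. If $f$ is birational, so is $F_2$. Thus the statements about generic orbits follow at once from Theorem \ref{con}.

For the second assertion of $(1)$, we use Lemma \ref{red}. Infinite orbits on curves are generic. A normal surface has finitely many singular points, so a tail of any dense orbit avoids them. This tail lifts to a well-defined orbit on a resolution that is an isomorphism over the smooth locus, and is therefore generic.

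For the second assertion of $(3)$, suppose that $\sum_{i=0}^r p_i(n) u_{n+i} = 0$ for all large $n$, where $p_i \in \qb[t]$. We may assume that $r \geq 1$ and $p_0 p_r \neq 0$. The birational self-map
\[ g(t, v_0, \dots, v_{r-1}) = \Big( t+1,\ v_1, \dots, v_{r-1},\ -\sum_{i<r} \frac{p_i(t)}{p_r(t)}\, v_i \Big) \]
of $\PP^{r+1}$ sends $P_n = (n, u_n, \dots, u_{n+r-1})$ to $P_{n+1}$, and is a local isomorphism at $P_n$, for all large $n$. Take $W_j$ as in Lemma \ref{dec} for a tail of this orbit. Then $g^s$ induces a birational self-map of $W_j$, which is a local isomorphism of $W_j$ at each point of the corresponding suborbit. This suborbit is dense in $W_j$, so one of its points is smooth on $W_j$, and hence all of them are. It therefore lifts to a smooth projective model of $W_j$, where it is generic. Consequently, along each residue class modulo $s$, the sequence $u_n$ is either eventually zero or eventually nonzero.
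\end{proof}

\begin{proof}[Proof of Theorem \ref{exact}]
Two applications of \eqref{prod} give
\[ \delta_1(F) = \max\{\delta_1(f), b, d\} = d. \]
We use the notation of Lemma \ref{chart}, and let $A$ be the coordinate ring of $X^{\circ}$. By \eqref{fund}, we have $\eta_n = o(b^n)$. So if $a$ is large and $\tau = \log a$, then
\[ h(\varphi(P_n)) + \log 2 \leq \tau b^n \qquad (n \geq 0). \]
The orbit of $Q$ lies in $X^{\circ} \times \bba^2$ and is well defined. Write $F^n(Q) = (P_n, t_n, z_n)$, so that $h(t_n) = \tau b^n$.

For $n \geq 0$, let $s(n)$ be the largest element of $\{0\} \cup (R + 1)$ not exceeding $n$, and abbreviate $s = s(n)$. Then $z_s = t_s$. For $s \leq j < n$ we have $\varphi(P_j) \neq 0$ and $z_{j+1} = \varphi(P_j) z_j^d + t_{j+1}$. Hence
\[ \big| h(z_{j+1}) - d\, h(z_j) \big| \leq h(\varphi(P_j)) + h(t_{j+1}) + \log 2 \leq 2\tau b^{j+1}. \]
Divide by $d^{j+1-s}$ and sum over $j$. Since $d \geq 5b$, we find
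\[ \big| d^{-(n-s)} h(z_n) - \tau b^s \big| \leq 2\tau b^s \sum_{i \geq 1} (b/d)^i \leq \tfrac{1}{2} \tau b^s. \]
In other words,
\begin{equation}\label{size}
\tfrac{1}{2}\, \tau\, b^{s(n)} d^{\,n - s(n)} \leq h(z_n) \leq \tfrac{3}{2}\, \tau\, b^{s(n)} d^{\,n - s(n)}.
\end{equation}

The other two coordinates have height $O(b^n)$, and $b^n \leq b^{s(n)} d^{\,n - s(n)}$. So the ample height of $F^n(Q)$ is comparable to $b^{s(n)} d^{\,n - s(n)}$. If $R$ is finite, then $s(n)$ is bounded, and $(1)$ follows. If $R$ is infinite, then $s(n) = n_i + 1$ for $n_i < n \leq n_{i+1}$. Therefore
\[ \limsup_{n \to \infty} \frac{s(n)}{n} = 1, \qquad \liminf_{n \to \infty} \frac{s(n)}{n} = \rho, \]
and $(2)$ follows.

To prove density, suppose that a nonzero $G \in A[t][z]$ vanishes on the orbit. Let $G_0 \in A[t]$ be its leading coefficient in $z$, and let $g \in A$ be the leading coefficient of $G_0$ in $t$. Let $n$ be large with $g(P_n) \neq 0$. Then $G_0(P_n, t_n) \neq 0$, for otherwise \eqref{root} would give $h(t_n) = O(\eta_n) = o(b^n)$. Applying \eqref{root} to $G$, we get
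\[ h(z_n) \leq C' b^n, \]
with $C'$ independent of $n$.

On the other hand, fix $L$ and apply Lemma \ref{runs}(1) to $\varphi g$. There are arbitrarily large $n$ with $g(P_n) \neq 0$ and $n - s(n) \geq L$. For these $n$, \eqref{size} gives $h(z_n) \geq \tfrac{1}{2} \tau\, 5^L b^n$. This is a contradiction when $L$ is large.
\end{proof}

\begin{remark}
Theorem \ref{exact} separates the two halves of Conjecture \ref{ksc}. Suppose that $R$ is infinite. Then $\alpha_F(Q)$ exists if and only if $n_{i+1}/n_i \to 1$, whereas $\ua_F(Q) = \delta_1(F)$ if and only if $n_{i+1}/n_i$ is unbounded. In particular, the mere existence of arithmetic degrees would exclude infinite return sets with exponentially large gaps. See \cite{BGKT10, Ya26} for results on the sparsity of return sets.
\end{remark}

\begin{proof}[Proof of Theorem \ref{charp}]
The height of a point of $\bba^3(\FF_p[T])$ is the largest degree of its coordinates. The degree of $F^n$ lies between $d^n$ and $2d^n$, so $\delta_1(F) = d$. We have $F^n(Q) = (T^n, (1-T)^n, z_n)$, where
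\[ z_{n+1} = \varphi_n z_n^d + T, \qquad \varphi_n = T^n + (1-T)^n - 1. \]
If $n = p^k m$ with $p \nmid m$, then $\varphi_n = \varphi_m^{p^k}$. Now $\varphi_1 = 0$, while for $m > 1$ the coefficient of $T$ in $\varphi_m$ is $-m \neq 0$. Also $\varphi_0 = 1$. So $\varphi_n = 0$ exactly when $n$ is a power of $p$.

It follows that $z_{p^k+1} = T$, and that for $p^k < j < p^{k+1}$,
\[ \deg z_{j+1} = d \deg z_j + \deg \varphi_j, \qquad 0 \leq \deg \varphi_j \leq j. \]
Hence
\begin{equation}\label{sizep}
d^{\,n - p^k - 1} \leq \deg z_n \leq (n+1)\, d^{\,n - p^k - 1} \qquad (p^k < n \leq p^{k+1}).
\end{equation}
Taking $n = p^k + 1$ gives $\la_F(Q) = 1$. On the range in \eqref{sizep}, the ratio $(n - p^k - 1)/n$ is largest at $n = p^{k+1}$. This gives $\ua_F(Q) = d^{\,1 - 1/p}$.

Suppose that the orbit is not dense. As its points are $\FF_p(T)$-rational, some nonzero $G \in \FF_p[T][u, v, z]$ vanishes on it. Let $g(u, v)$ be the leading coefficient of $G$ in $z$. Whenever $g(T^n, (1-T)^n) \neq 0$, the equation $G = 0$ gives $\deg z_n = O(n)$. By \eqref{sizep}, for large $k$ we therefore have
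\[ g(T^n, (1-T)^n) = 0 \qquad \text{whenever } \tfrac{1}{2}(p^k + p^{k+1}) \leq n \leq p^{k+1}. \]
The left side is a fixed linear combination of the $n$-th powers of finitely many distinct elements $T^i (1-T)^j$. It vanishes at arbitrarily many consecutive integers, so Vandermonde's determinant shows that all its coefficients are zero. Thus $g = 0$, a contradiction.
\end{proof}

\end{document}
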